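\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Cv}{\mathcal C}
\newcommand{\Ball}{\mathcal B}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\mathrm{Tr}\,}
\newcommand{\h}{{\rm h}}
\newcommand{\s}{{\rm s}}

\begin{document}

\title{\bf The renormalized free energy of dilute matter coupled to the quantized electromagnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lieb and Loss bounded the free energy of electrons and nuclei in non-relativistic QED from below. They asked that this free energy split into self-energies, linear in the densities, and a part that does not depend on the ultraviolet cutoff. We prove this splitting at low density $\rho$, with an error $o(\rho^{3/2})$, and identify both parts. The self-energies are the free energies of single dressed particles. The rest is the ideal gas term plus the Debye--H\"uckel term. The result holds for every positive temperature, cutoff, fine structure constant and nuclear charge. It includes the electron spin, an applied magnetic field and, for nuclei with a repulsive core, the hyperfine interaction. We also prove that charges are screened according to Debye's law in the presence of the field. The proof squeezes the QED partition function between two classical ones.
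\end{abstract}

\section{Introduction}

The theorem of Lieb and Lebowitz \cite{LLeb} gives a free energy to electrons and nuclei that interact by Coulomb forces alone. Magnetic forces cannot simply be added to that theory, because the $r^{-3}$ potential between spins is unstable. Lieb and Loss \cite{LLo} proposed to couple the particles to the quantized field, which generates these forces by itself. They set two requirements for the resulting free energy per unit volume $f$ \cite[Sect.~2, item~4]{LLo}.

a) It should have the form $f=f_\infty+\sum_a g_a\rho_a$, where $\rho_a$ is the density of species $a$ and the ultraviolet cutoff $\Lambda$ occurs only in the self-energies $g_a$.

b) The renormalized part $f_\infty$ should vanish with the density.

They obtained a \emph{lower bound} of this form when $\alpha$ and $Z\alpha^2$ are small. Here we show that $f$ itself has this form at low density, through order $\rho^{3/2}$, with no condition on $\alpha$, $Z$ or $\Lambda$. To this order the whole effect of the field is to dress each particle separately.

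Earlier rigorous work on the equation of state leaves out the field. The law of Debye and H\"uckel \cite{DH} was justified for classical systems in \cite{BF,Im,Ke}. Fontaine \cite{Fo} derived it for charge symmetric quantum particles with Boltzmann statistics, in a combined classical and mean field limit. For electrons and nuclei the ideal gas term is due to Lebowitz and Pe\~na \cite{LP}, and a joint limit of low density and temperature is treated in \cite{Fe,CLY,GS}. The formal virial expansion is reviewed in \cite{BM}. With the field one has the stability theorems \cite{LLS,BFG,FFG}, the bound of \cite{LLo}, and a formal Mayer expansion for spinless particles \cite{BMR}, whose loop representation we use. We know of no earlier proof of an asymptotic formula for $f$ in the presence of the field.

The field creates three difficulties. First, the self-energy is of order $\rho$, which is larger than the effect we seek. We can therefore afford neither the diamagnetic inequality nor the sacrifice of a fixed fraction of the field energy. Second, the forces carried by the field are not screened, decay only like $r^{-3}$, and enter the functional integral with complex weights. Third, $n$ spins in a small box attract with an energy of order $n^2$, and only the orbital coupling to the same field prevents collapse.

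Our remedy is to enclose each particle in a ball whose radius is comparable to the distance to its nearest neighbor. Particles in large balls are weakly coupled to each other, and their self-energy can be kept exactly. The few remaining particles are handled by a local stability estimate.

\section{Basic Definitions}

\underline{\textit{Units}}: As in \cite{LLo}, $\hbar=c=1$ and the electron mass is $1/2$.

Species $a$ has charge $e_a$, mass $M_a/2$, $q_a$ spin states and a magnetic moment $\mu_a$, which is a triple of Hermitian $q_a\times q_a$ matrices. Species $0$ consists of electrons. They are fermions with $e_0=-\sqrt\alpha$, $M_0=1$, $q_0=2$ and $\mu_0=-\sqrt\alpha\,\sigma$. The finitely many other species are nuclei of either statistics, with $e_a=Z_a\sqrt\alpha$ and $Z_a$ a positive integer. There are $N_a$ particles of species $a$ and $N$ in all. Their positions $X=(x_1,\dots,x_N)$ lie in a bounded open set $\Omega$, with Dirichlet conditions. We write $e_i$, $M_i$, etc., for the data of particle $i$, and $\Sym$ for the group of permutations of identical particles.

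The field lives on a torus $\mathcal U\supset\Omega$ of side $L$. In the Coulomb gauge
\[
A(x)=\sum_{k\neq0}\sum_{\lambda=1,2}\sqrt{\frac{2\pi}{L^3|k|}}\,\chi(k)\,\epsilon_\lambda(k)\big(a_\lambda(k)e^{ik\cdot x}+a^*_\lambda(k)e^{-ik\cdot x}\big),
\]
$B={\rm curl}\,A$ and $H_f=\sum|k|\,a^*_\lambda(k)a_\lambda(k)$. The form factor $\chi$ is real, radial and smooth, and it vanishes for $|k|\ge\Lambda$. We also allow a constant applied field $B_0$, with potential $A_0=\frac12B_0\times x$. The Hamiltonian is
\begin{equation}
H=\sum_iT_i+V+W+H_f,\qquad V=\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|},
\end{equation}
where
\[
T_i=\frac{\Pi_i^2}{M_i}-\mu_i\cdot(B(x_i)+B_0),\qquad \Pi_i=p_i-e_i(A+A_0)(x_i).
\]
For an electron $T_i=(\sigma\cdot\Pi_i)^2\geq 0$ is the Pauli operator. The term $W$ is a repulsive nuclear core: each pair of nuclei at a distance $r\le r_0$ contributes $w_0r^{-4}$. We assume $w_0>0$ if some nucleus has a magnetic moment, and otherwise $w_0\ge0$. The model of \cite{LLo} is the case with no nuclear moments and $w_0=0$, $B_0=0$.

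Only finitely many modes couple to the particles, and the others are ignored. For fixed $N$ and $L$ the operator $H$ is defined by its quadratic form, and $\Z=\tr e^{-\beta H}$ is finite. With $\Z_0=\tr e^{-\beta H_f}$ we put
\begin{equation}\label{f}
f=-\frac1\beta\lim_{|\Omega|\to\infty}\lim_{L\to\infty}\frac1{|\Omega|}\ln\frac{\Z}{\Z_0}.
\end{equation}
The domains tend to infinity in the sense of van Hove: for each $t$, the points within distance $t$ of $\partial\Omega$ fill a volume $o(|\Omega|)$. The system is neutral, $\sum N_ae_a=0$, and $N_a/|\Omega|\to\rho_a$. The total density is $\rho$, and the ratios $\rho_a/\rho>0$ are fixed. We do not need the limits in (\ref{f}) to exist. Our results hold for all accumulation values.

The inverse Debye length $\kappa$ is given by $\kappa^2=4\pi\beta\sum_a\rho_ae_a^2$. If $\Z^{(a)}$ is the partition function for a single particle of species $a$ and the field, we define
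\begin{equation}\label{zeta}
\zeta_a=\lim_{|\Omega|\to\infty}\lim_{L\to\infty}\frac{\Z^{(a)}}{|\Omega|\,\Z_0},\qquad
g_a=-\frac1\beta\ln\frac{\zeta_a}{\zeta_a^0},\qquad
\zeta_a^0=q_a\Big(\frac{M_a}{4\pi\beta}\Big)^{3/2}.
\end{equation}
These limits exist and $\zeta_a>0$; see Appendix \ref{loops}.

Throughout, $\rho$ is small, $\Omega$ is large depending on $\rho$, and $L$ is large depending on both. Positive constants $c,C$ may depend on $\beta$ and on the parameters of the model, but not on $\rho$, $\Omega$ or $L$. All bounds are continuous in the densities, so we do not distinguish $N_a/|\Omega|$ from $\rho_a$. The ball with center $y$ and radius $r$ is $\Ball(y,r)$.

\section{Main Theorems and Proof}\label{main}

\begin{thm}[Renormalized free energy]\label{T1}
For every $\beta>0$ and every choice of the parameters of the model, as $\rho\to0$,
\begin{equation}
f=f_\infty+\sum_ag_a\rho_a+o(\rho^{3/2}),\qquad
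\beta f_\infty=\sum_a\rho_a\Big(\ln\frac{\rho_a}{\zeta^0_a}-1\Big)-\frac{\kappa^3}{12\pi}.
\end{equation}
\end{thm}

\begin{thm}[Screening]\label{T2}
Let $\varphi$ be a smooth function on $[0,\infty)$ that has compact support and is constant near $0$. Let $\langle\cdot\rangle$ be the Gibbs state of $H$. If the limits in (\ref{f}) are taken first and then $\rho\to0$,
\begin{equation}
\frac{\big\langle\sum_{i\ne j}e_ie_j\,\varphi(\kappa|x_i-x_j|)\big\rangle}{\sum_ie_i^2}\longrightarrow-\int_{\R^3}\varphi(|x|)\frac{e^{-|x|}}{4\pi|x|}\,dx .
\end{equation}
\end{thm}

{\it REMARK:\/} The cutoff, the magnetic moments and $B_0$ appear only in $g_a$. This is not a foregone conclusion. Photons with the plasma dispersion law $\sqrt{k^2+\omega_p^2}$ would add $-\omega_p^3/6\pi$ to $\beta f$, and this is also of order $\rho^{3/2}$. Theorem \ref{T1} shows that there is no such term. We stress what is not proved: the error is not uniform in $\Lambda$, and nothing is said about high densities. Moreover our $g_a$, unlike those envisaged in \cite{LLo}, are allowed to depend on the temperature.

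Both theorems come from a comparison with classical particles. Let $h(t)=1-\frac32t+\frac12t^3$ for $t\le1$ and $h(t)=0$ for $t>1$. Then $h(|x-y|/s)$ is the volume of the set of centers of balls of diameter $s$ that contain $x$ and $y$, divided by the volume of one such ball. It is positive definite, and \cite{FdL}
\begin{equation}\label{fdl}
\frac1r=\frac83\int_0^\infty h(r/s)\,\frac{ds}{s^2}.
\end{equation}
Let $V(s_1,s_2)$ be the part of $V$ that comes from $s_1<s<s_2$. Positive definiteness gives
\begin{equation}\label{pos}
V(s,\infty)\ge-CN/s .
\end{equation}

Put $R_0=\rho^{-1/15}$, and let $R$ be the largest number of the form $2^jR_0$ not exceeding $\rho^{-1/3}$. Let $d_i=\min_{j\ne i}|x_i-x_j|$ and
\[
\Psi=\sum_i\psi(d_i),\qquad
\psi(d)=\begin{cases}1,&d\le200R_0,\\ \min(d,R)^{-2},&d>200R_0.\end{cases}
\]
Let $\mathcal A$ be the set where $d_i>200R_0$ and ${\rm dist}(x_i,\partial\Omega)>5R$ for all $i$. Finally, $\langle\cdot\rangle_0$ is the average over independent uniform points in $\Omega$, and
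\[
\Z_{\rm id}=\Z_0\prod_a\frac{(\zeta_a|\Omega|)^{N_a}}{N_a!}.
\]

\begin{thm}[Comparison with a classical gas]\label{T3}
For every bounded $\Sym$-invariant function $G(X)$,
\begin{align}
\tr e^{-\beta(H+G)}&\le\Z_{\rm id}\,\big\langle\exp\{-\beta V(1,\infty)-\beta G+C\Psi\}\big\rangle_0,\label{up}\\
\tr e^{-\beta H}&\ge\Z_{\rm id}\,\big\langle\one_{\mathcal A}\exp\{-(1+CR_0^{-3})\beta V-C\rho^{-2/15}\Psi\}\big\rangle_0.\label{low}
\end{align}
\end{thm}

The classical averages are evaluated in Section \ref{classical}, with the following outcome. Let $I(u)=\frac12(2\pi)^{-3}\int[u-\ln(1+u)]\,dk$, so that $I(k^{-2})=1/12\pi$. Let $\hat\varphi$ be the Fourier transform of $\varphi(|x|)$.

\begin{lm}\label{Lcl}
Let $G_\varphi=\kappa\sum_{i<j}e_ie_j\varphi(\kappa|x_i-x_j|)$ and let $|t|$ be small. The logarithm of the average in (\ref{up}) with $G=tG_\varphi$ is at most $\kappa^3|\Omega|\,(I(k^{-2}+t\hat\varphi/4\pi)+o(1))$. The logarithm of the average in (\ref{low}) is at least $\kappa^3|\Omega|\,(1/12\pi-o(1))$. Here $o(1)\to0$ as $\rho\to0$.
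\end{lm}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
The first theorem follows from the case $t=0$ and Stirling's formula. For the second, the Peierls--Bogoliubov inequality gives
\[
-t\beta\langle G_\varphi\rangle\le\ln\tr e^{-\beta(H+tG_\varphi)}-\ln\Z
\le\kappa^3|\Omega|\big(I(k^{-2}+t\hat\varphi/4\pi)-I(k^{-2})+o(1)\big).
\]
Let $\rho\to0$, and then let $t\to0$ from either side. We find
\[
-\frac{\beta\langle G_\varphi\rangle}{\kappa^3|\Omega|}\to\frac1{8\pi}\int\frac{\hat\varphi(k)}{1+k^2}\frac{dk}{(2\pi)^3}.
\]
Since $\sum_ie_i^2=\kappa^2|\Omega|/4\pi\beta$, this is the assertion.
\end{proof}

We turn to Theorem \ref{T3}. An \emph{arrangement} $Y$ gives each particle a center $y_i$ and a radius $r_i$, in one of two ways. An \emph{isolated} particle has $R_0\le r_i\le R$ and $|y_i-y_j|\ge90\max(r_i,r_j)$ for all $j\ne i$. A \emph{crowded} particle has $r_i=1$ and $y_i\in\mathbb Z^3$. The number of crowded particles with center $y$ is $n_y$, and sums over $y$ run over the sites with $n_y>0$. We put $t_y=\sum_{|y'-y|\le5}n_{y'}$, and note that
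\begin{equation}\label{ty}
\sum_yt_y^p\le C_p\sum_yn_y^p\qquad(p\ge1).
\end{equation}
With a small constant $\varepsilon>0$, fixed in Section \ref{balls}, define
\begin{equation}
H_Y=\sum_{\rm isolated}T_i+\sum_{\rm crowded}\frac{\Pi_i^2}{3M_in_{y_i}^2}+H_f-\varepsilon\sum_y\|B\|^2_{H^3(\Ball(y,5))}.
\end{equation}
Here particle $i$ is confined to $\Ball(y_i,3r_i)$ by Dirichlet conditions, and \emph{no} statistics is imposed. The density $K_Y\ge0$ is defined by $\tr Fe^{-\beta H_Y}=\Z_0\int F(X)K_Y(X)\,dX$ for bounded functions $F$.

We split the form factor into a soft and a hard part, $\chi_\s=\chi\sin\vartheta(|k|/\rho)$ and $\chi_\h=\chi\cos\vartheta(|k|/\rho)$. The function $\vartheta$ is smooth, equals $\pi/2$ on $[0,1]$ and vanishes on $[2,\infty)$. The next two lemmas are proved in Sections \ref{boxes} and \ref{balls}.

\begin{lm}\label{Lcr}
Consider functions supported in $\{|x_i-y_i|\le2r_i\ \text{for all }i\}$ that are antisymmetric in electrons with a common center. On such functions
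\[
\sum_iT_i+V(0,1)+W+H_f\ge H_Y+\sum_y\big(c\,n_y^{4/3}-Cn_y\big).
\]
\end{lm}

\begin{lm}\label{Lball}
Let $|x_i-y_i|\le2r_i$ for all $i$. Then
\begin{equation}\label{Kup}
K_Y(X)\le\prod_i\zeta_i\ \exp\Big\{C\sum_{\rm isolated}r_i^{-2}+C\sum_yn_y\ln(2n_y)\Big\}.
\end{equation}
If all particles are isolated and $\chi$ is replaced by $\chi_\h$ in $H_Y$ (but not in $\zeta_i$), then
\begin{equation}\label{Klow}
K_Y(X)\ge\prod_i\zeta_i\ \exp\Big\{-C\sum_ir_i^{-2}\Big\}.
\end{equation}
\end{lm}

\begin{proof}[Proof of (\ref{up})]
For $r\in\{1,R_0,2R_0,4R_0,\dots,R\}$ choose functions $\theta_r(d)\ge0$ with $\sum_r\theta_r^2=1$ and $|\theta_r'|\le C/r$. We require that $\theta_1$ be supported in $[0,200R_0]$, that $\theta_R$ be supported in $[100R,\infty)$, and that every other $\theta_r$ be supported in $[100r,400r]$. Choose a smooth $\phi\ge0$ supported in $\Ball(0,2)$ with $\sum_{n\in\mathbb Z^3}\phi(x-n)^2=1$. For $Y=(y_i,r_i)_{i\le N}$ with $y_i\in r_i\mathbb Z^3$ put
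\[
\Phi_Y(X)=\prod_i\theta_{r_i}(d_i)\,\phi\Big(\frac{x_i-y_i}{r_i}\Big).
\]
Then $\sum_Y\Phi_Y^2=1$. If $\Phi_Y(X)>0$, then $Y$ is an arrangement and
\begin{equation}\label{psi}
\sum_{\rm isolated}r_i^{-2}+\sum_yn_y\le C\Psi(X).
\end{equation}
Each factor of $\Phi_Y$ is normalized separately, so the cross terms in $\sum_Y|\nabla\Phi_Y|^2$ vanish. Since $|\nabla d_i|^2\le2$, this sum is at most $C\Psi$. The IMS formula and Lemma \ref{Lcr} now give
\[
H+G\ge\sum_Y\Phi_Y(H_Y+E_Y)\Phi_Y+V(1,\infty)+G-C\Psi,\qquad E_Y=c\sum_yn_y^{4/3}.
\]

On the physical Hilbert space the terms of the sum are constant along each orbit $\Sym Y$. We pick one $Y$ from each orbit and set $J_Yu=|\Sym Y|^{1/2}\Phi_Yu$. The direct sum of these maps is an isometry. With $F=\exp\{-\beta(V(1,\infty)+G-C\Psi)\}$, Lemma \ref{B1} yields
\[
\tr e^{-\beta(H+G)}\le{\sum_Y}'e^{-\beta E_Y}\,\tr\big(e^{-\beta H_Y}J_YFJ_Y^*\big),
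\]
where the prime indicates the sum over representatives.

Let $\Theta_Y=\sum_{Y'\in\Sym Y}\Phi_{Y'}^2$. This function is $\Sym$-invariant, and $\sum'\Theta_Y=1$. The adjoint $J_Y^*$ contains the (anti)symmetrizer, which is an average over $\Sym$. Schwarz's inequality for that average gives
\[
J_YFJ_Y^*\le F\,\Theta_Y\,\one(\Phi_Y>0,\ X\in\Omega^N).
\]
We insert (\ref{Kup}) and (\ref{psi}). The resulting integrand is $\Sym$-invariant except for $\one(\Phi_Y>0)$, which we may therefore replace by $|\Sym|^{-1}\#\{\pi\in\Sym:\Phi_Y(\pi X)>0\}$. This number of permutations is at most $\prod_yt_y^{n_y}$, because an isolated particle can be matched in only one way. By (\ref{ty}),
\[
\sum_y\big(Cn_y\ln(2n_y)+n_y\ln t_y\big)-\beta E_Y\le C\sum_yn_y\le C\Psi .
\]
Summing the $\Theta_Y$ gives (\ref{up}).
\end{proof}

\begin{proof}[Proof of (\ref{low})]
The ratio $\Z/\Z_0$ does not change if the field is replaced by the sum of two independent fields with form factors $\chi_\h$ and $\chi_\s$. (Rotate the two oscillators of each mode.) Take the soft field in its Planck state as a trial state. The linear terms then vanish, and the quadratic term costs at most $C\rho N\le C\Psi$. Hence we may replace $\chi$ by $\chi_\h$.

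Put $\eta=\ln(1/\rho)$ and $r_i(X)=\min(\max(d_i/100,1),R)$. For $Y\in\R^{3N}$ we now define
\[
\Phi_Y(X)^2=\prod_i\frac{\eta^3}{8\pi r_i(X)^3}\,e^{-\eta|x_i-y_i|/r_i(X)},\qquad\Theta_Y=\sum_{\pi\in\Sym}\Phi_{\pi Y}^2 .
\]
Since $\int\Phi_Y^2\,dY=1$, the Golden--Thompson inequality gives
\[
\Z\ge|\Sym|^{-1}\int\tr e^{-\beta H+\ln\Theta_Y}\,dY .
\]
We keep only those $Y\in\Omega^N$ with $d_i(Y)\ge100R_0$ and ${\rm dist}(y_i,\partial\Omega)>3R$. With $r_i=r_i(Y)$ they are arrangements of isolated particles. Restrict the trace to the (anti)symmetrizations of functions supported in $\prod_i\Ball(y_i,3r_i)$. By the min-max principle it is then at least $\tr\exp\{-\beta H_Y-\beta V+\ln\Phi_Y^2\}$.

On this product of balls $r_i(X)/r_i\in[0.94,1.06]$. A particle is the nearest neighbor of boundedly many others, so $|\nabla\ln\Phi_Y^2|^2\le C\eta^2\sum r_i^{-2}$. Following Onsager \cite{On}, spread the charge $e_i$ over the sphere of radius $r_i$ about $x_i$. Let $\mathcal E$ be the electric field of all the spheres. Then
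\[
\widetilde V:=V+\sum_i\frac{e_i^2}{2r_i}=\frac1{8\pi}\int|\mathcal E|^2 .
\]
Inside the $i$-th sphere $\mathcal E$ is harmonic, and $\nabla_iV=-e_i\mathcal E(x_i)$. The mean value property gives $|\nabla V|^2\le CR_0^{-3}\widetilde V$. Consequently, for $C_1$ large enough, the function
\[
U=\beta V-\ln\Phi_Y^2+C_1R_0^{-3}\widetilde V+C_1\eta^2\sum_ir_i^{-2}
\]
satisfies $U-\beta\sum_i M_i^{-1}|\nabla_iU|^2\ge\beta V-\ln\Phi_Y^2$. By Lemma \ref{B2} the trace is at least $\Z_0\int K_Ye^{-U}dX$.

Finally we restrict the double integral to $X\in\mathcal A$ and $|x_i-y_i|\le r_i(X)$. Such $Y$ are among those we kept, and (\ref{Klow}) applies. The $Y$-integral of $\Phi_Y^2$ over this set is $(1-e^{-\eta}(1+\eta+\eta^2/2))^N\ge e^{-\Psi}$. Since $R_0^{-3}r_i^{-1}\le\rho^{-2/15}r_i^{-2}$, all errors are bounded by $C\rho^{-2/15}\Psi$.
\end{proof}

\section{Crowded Boxes}\label{boxes}

Here we prove Lemma \ref{Lcr}. In the Schr\"odinger representation of the field, $A$ may be treated as a fixed smooth function. Let $b=b_y$ be the $C^1$ norm of $B+B_0$ on $\Ball(y,4)$. By Sobolev's inequality $b^2\le C\|B\|^2_{H^3(\Ball(y,5))}+C$. We can therefore afford an error $\varepsilon'b^2$ at each site, with $\varepsilon'$ a small multiple of $\varepsilon$.

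\emph{Electrostatics.} Let $\delta(x)$ be the distance from $x$ to the nearest nucleus. Let $D_j$ be the distance from nucleus $j$ to the nearest other nucleus. For nuclei of equal charge $Z$, the inequality of Baxter and Lieb--Yau \cite{LY} (see also \cite[Ch.~5]{LS}) reads
\[
\frac V\alpha\ge-\sum_{\rm electrons}\frac{2Z+1}{\delta(x_i)}+\frac{Z^2}4\sum_{\rm nuclei}\frac1{D_j}.
\]
For charges $1\le Z_j\le Z$ it holds with $1/4$ in place of $Z^2/4$. To see this, as in \cite{DaL}, give nucleus $j$ the charge $Z$ with probability $Z_j/Z$, remove it otherwise, and average.

The pair potential of $V(0,1)$ is
\[
v(r)=\frac{(1-r)_+^3(3+r)}{3r}=\frac1r\int_0^1h(r/s)\,\tfrac43(s+s^3)\,ds .
\]
Thus $V(0,1)$ is a positive superposition of the Coulomb energies inside balls of diameter at most $1$. Applying the inequality in each ball gives
\[
V(0,1)\ge-C\sum_{\rm electrons}U(x_i)+\frac\alpha4\sum_{\rm nuclei}v(D_j),\qquad U=\frac{\one(\delta<1)}{\delta}.
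\]
Isolated particles do not contribute to the right side.

\emph{Nuclei.} Suppose $k\ge2$ nuclei have center $y$. The balls of radius $D_j/2$ about them are disjoint and lie in $\Ball(y,4)$. By Jensen's inequality $\sum D_j^{-p}\ge ck^{1+p/3}$ for $p=1,4$. Since $v(r)\ge1/r-3$, the nuclear repulsion and $W$ supply at least $ck^{4/3}+cw_0k^{7/3}-Ck$ at this site. This is also true for $k\le1$. The nuclear moments, if any, cost at most $Ckb\le\varepsilon'b^2+Ck^2$, and $Ck^2$ is absorbed by the term with $w_0$.

\emph{Electrons.} Let $\mathcal N(E)$ be the number of Dirichlet eigenvalues not exceeding $E$ of the Pauli operator $T$ in $\Ball(y,2)$. We claim that
\begin{equation}\label{count}
\mathcal N(E)\le C\big(E^{3/2}+bE^{1/2}+b^{4/3}\big),\qquad E\ge1 .
\end{equation}
(Much finer estimates of this type are in \cite{ES,FFG}.) By monotonicity it is enough to take $E\ge1+b^{2/3}$. Localize in $CE^{3/2}$ overlapping cubes of side $E^{-1/2}$, at an IMS cost $CE$. In each cube, and in a suitable gauge, the vector potential differs from that of a constant field of strength at most $b$ by at most $Cb/E\le C\sqrt E$. There $T\ge\frac12T_{\rm const}-CE$. The explicit heat kernel of $T_{\rm const}$ at time $1/E$ is at most $CE^{1/2}(E+b)$ on the diagonal. Each cube thus has at most $CE^{-1}(E+b)$ eigenvalues below $CE$, which proves (\ref{count}).

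Suppose $n$ electrons have center $y$, and put $t=t_y$ and $E=t^{2/5}$. At most $t$ nuclei contribute to $U$ in $\Ball(y,2)$, so $\int_{\Ball(y,2)}(U-E)_+^{5/2}\le CtE^{-1/2}$. For $0\le\theta\le1$ we have $T\ge\theta T\ge\theta\Pi^2-C\theta b$. We use the kinetic energy in three equal parts:
\begin{align*}
\tfrac13\sum T_i&\ge\frac1{3n_y^2}\sum\Pi_i^2-Cb,\\
\sum\big(\tfrac13T_i-CU(x_i)\big)&\ge-C_2En-C\big(1+(b/E)^{3/2}\big)tE^{-1/2},\\
\tfrac13\sum T_i&\ge(C_2+1)E\,\big[n-\mathcal N(3(C_2+1)E)\big].
\end{align*}
The first line uses $\theta=n_y^{-2}$. The second uses $\theta=E/(E+b)$, the bound $U\le E+(U-E)_+$, and the magnetic Lieb--Thirring inequality $\tr(\Pi^2-w)_-\le C\int w_+^{5/2}$ \cite[Ch.~4]{LS}. The third is the Pauli principle.

Adding the three lines, we gain $En\ge n^{4/3}$. By (\ref{count}) we lose at most
\[
C\big(b+t+b^{3/2}t^{1/5}+bt^{3/5}+b^{4/3}t^{2/5}\big)\le\varepsilon'b^2+Ct^{6/5}.
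\]
Now sum over $y$ and use (\ref{ty}), $n+k=n_y$ and $6/5<4/3$. This proves Lemma \ref{Lcr}. \qed

\section{Particles in Separate Balls}\label{balls}

Here we prove Lemma \ref{Lball}. Since $H_Y$ is a magnetic Schr\"odinger operator in finitely many variables, the Feynman--Kac--It\^o formula \cite{Si,LHB,BMR} gives
\begin{equation}\label{fki}
K_Y(X)=\E\prod_{\rm isolated}F_i(A)\prod_yF_y(A).
\end{equation}
Now $A(t,x)$ is a centered Gaussian field with covariance $\sum_{\nu\in2\pi\mathbb Z/\beta}e^{i\nu(t-t')}\Cv^\nu(x-x')$, where
\[
\Cv^\nu(x)=\frac{4\pi}{\beta L^3}\sum_{k\ne0}\frac{\chi(k)^2}{\nu^2+k^2}\Big(1-\frac{k\otimes k}{k^2}\Big)e^{ik\cdot x}.
\]
The factor of an isolated particle is
\[
F_i=\Big(\frac{M_i}{4\pi\beta}\Big)^{3/2}\!\int\! d\omega\,\one\big(\omega\subset\Ball(y_i,3r_i)\big)\,e^{ie_i\int(A+A_0)\cdot d\omega}\ {\rm tr}\,\mathcal Te^{\int_0^\beta\mu_i\cdot(B+B_0)dt}.
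\]
Here $d\omega$ is the Brownian bridge for $p^2/M_i$ from $x_i$ to $x_i$ in time $\beta$, the fields are evaluated at $(t,\omega_t)$, and $\mathcal T$ denotes time ordering. The factor $F_y$ is the product of $n_y$ such expressions, with $M_i$ replaced by $3M_in_y^2$ and $\mu_i$ by $0$, and of $e^{Q_y}$, where $Q_y(A)=\varepsilon\int_0^\beta\|B\|^2_{H^3(\Ball(y,5))}dt$.

For complex linear functionals put $\Cv(\ell,\ell')=\E\,\ell(A)\ell'(A)$. In law $A=A_\h+A_\s$ with independent summands, so $\Cv=\Cv_\h+\Cv_\s$. Let $D_0=\nabla$, and let $D_\nu=1$ for $\nu\ne0$. For a vector field $u$ put $\|u\|_i=\max_{j\le8}r_i^j\sup_{\Ball(y_i,8r_i)}|\nabla^ju|$. We say that $\ell$ has \emph{size} $m$ at $i$ if
\begin{equation}\label{size}
|\ell(e^{i\nu t}u)|\le m_\nu\|D_\nu u\|_i\quad\text{for all }u,\nu,\qquad m^2=\sum_\nu\frac{m_\nu^2}{1+\nu^2}.
\end{equation}
The same definition is used at a site $y$, with radius $1$. The gradient at $\nu=0$ expresses gauge invariance. Appendix \ref{loops} proves the following.

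\begin{lm}\label{Lrep}
There are complex measures $\lambda_i,\lambda_y$ on functionals with $F_i=\int e^{\ell(A)}d\lambda_i$ and $F_y=\int e^{\ell(A)}d\lambda_y$, and probability measures $\pi_i,\pi_y$, such that for $p\ge2$:

(i) The measure $\tilde\lambda_i=e^{\Cv_\h(\ell,\ell)/2}\lambda_i$ satisfies $|\tilde\lambda_i|\le C\pi_i$, and $\tilde\zeta_i:=\int d\tilde\lambda_i=\zeta_i+O(r_i^{-2})$. The size obeys $\|m\|_{L^p(\pi_i)}\le C\min(p,r_i\sqrt p)$.

(ii) $|\lambda_y|\le(Cn_y^3)^{n_y}\pi_y$ and $\|m\|_{L^p(\pi_y)}\le C\sqrt p$. For real $t$ and real $A$, $\int e^{t\,{\rm Re}\,\ell(A)}d\pi_y=e^{t^2Q_y(A)}$.
\end{lm}

Put $\delta=R_0^{-1/3}$. By (i), $e^x\le1+xe^x$ and Schwarz's inequality, we have for $k\ge1$
\begin{equation}\label{mom}
\int e^{3\delta m^2/r_i^2}d\pi_i\le1+Cr_i^{-2},\qquad\int m^ke^{\delta m^2/r_i^2}d\pi_i\le C^kk!\,.
\end{equation}

For $L=\infty$ the symbols of $D_\nu D_\nu\Cv_\h^\nu$ and $D_\nu D_\nu\Cv_\s^\nu$ have $j$-th derivatives bounded by $C_j(1+\nu^2)^{-1}|k|^{-j}$. They are supported in $\rho\le|k|\le\Lambda$ and in $|k|\le2\rho$, respectively. A dyadic decomposition in $k$ gives
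\[
|\nabla^jD_\nu D_\nu\Cv^\nu_\h(x)|\le\frac{C_j|x|^{-3-j}}{(1+\nu^2)(1+\rho|x|)},\qquad
|\nabla^jD_\nu D_\nu\Cv^\nu_\s(x)|\le\frac{C_j\rho^{3+j}}{1+\nu^2}.
\]
For $j\le16$ these bounds persist on any fixed bounded set when $L$ is large, because the Riemann sums converge. Let $i$ be isolated, and let $j$ be another isolated particle or a site. Then
\begin{equation}\label{pair}
|\Cv_\h(\ell_i,\ell_j)|\le\epsilon_{ij}m_im_j,\quad\epsilon_{ij}=\frac{C|y_i-y_j|^{-3}}{1+\rho|y_i-y_j|},\qquad\Cv_\s(\ell_i,\bar\ell_i)\le C\rho^3m_i^2 .
\end{equation}
The balls $\Ball(y_i,8r_i)$ of the isolated particles are disjoint, and $r_i^2\le r_i^3/R_0$. Comparison with an integral gives
\begin{equation}\label{sums}
\sum_{i\ {\rm isolated},\,i\neq j}\epsilon_{ij}r_i^2\le CR_0^{-1}\ln(1/\rho),\qquad\sum_y\epsilon_{iy}\le C\ln(1/\rho).
\end{equation}
For isolated $i,j$ we abbreviate $u_{ij}=\Cv_\h(\ell_i,\ell_j)$. Since $2m_im_j\le m_i^2r_j^2/r_i^2+m_j^2r_i^2/r_j^2$, every set $P$ of isolated particles satisfies
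\begin{equation}\label{stab}
\sum_{i<j\in P}|u_{ij}|\le CR_0^{-1}\ln(1/\rho)\sum_{i\in P}m_i^2/r_i^2 .
\end{equation}

\begin{proof}[Proof of (\ref{Klow})]
For a set $S$ of particles let
\[
\Xi(S)=\int\prod_{i\in S}\frac{d\tilde\lambda_i}{\tilde\zeta_i}\prod_{i<j\in S}e^{u_{ij}} .
\]
Then $K_Y=\Xi(\{1,\dots,N\})\prod\tilde\zeta_i$. We use the polymer method \cite{GK} in its inductive form \cite{Do}. Write $e^u=1+(e^u-1)$, expand, and separate the connected component of $i$. This gives
\begin{equation}\label{rec}
\Xi(S)=\Xi(S\setminus i)+\sum_{i\in P\subset S,\ |P|\ge2}z(P)\,\Xi(S\setminus P),
\end{equation}
where $z(P)$ is the integral of the sum over connected graphs on $P$. Every connected graph contains a spanning tree $T$, so that sum is bounded by $e^{\sum_{i<j\in P}|u_{ij}|}\sum_T\prod_{ij\in T}|u_{ij}|$. By (\ref{mom}), (\ref{pair}) and (\ref{stab}),
\[
|z(P)|\le\sum_T\prod_{ij\in T}\epsilon_{ij}\prod_{j\in P}C^{\deg j}(\deg j)!\,.
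\]
Root the trees at $i$. Up to a factor $2^{\deg j}$, each factorial counts the orderings of the children of $j$. There are at most $4^n$ ordered rooted trees with $n$ edges, and $\sup_i\sum_j\epsilon_{ij}$ is small by (\ref{sums}). Therefore
\[
\sum_{P\ni i}2^{|P|}|z(P)|\le\epsilon_i:=C\sum_j\epsilon_{ij}\le\tfrac12 .
\]
Induction on $|S|$ in (\ref{rec}) shows that $|\Xi(S)/\Xi(S\setminus i)-1|\le\epsilon_i$. Hence $|\Xi(\{1,\dots,N\})|\ge e^{-2\sum\epsilon_i}$. By symmetry and (\ref{sums}), $\sum_{i,j}\epsilon_{ij}\le\sum_{i,j}\epsilon_{ij}r_j^2/r_i^2\le\sum_ir_i^{-2}$. Since $K_Y\ge0$, (\ref{Klow}) follows.
\end{proof}

\begin{proof}[Proof of (\ref{Kup})]
Indices $i,j$ now denote isolated particles. Put $\ell_*=\sum_y\ell_y$ and $v_i=\ell_i(A_\s)+\Cv_\h(\ell_i,\ell_*)$. Integrating out $A_\h$ in (\ref{fki}), we get
\[
K_Y=\E\int\prod_yd\lambda_y\ e^{\ell_*(A_\s)+\Cv_\h(\ell_*,\ell_*)/2}\int\prod_id\tilde\lambda_i\prod_ie^{v_i}\prod_{i<j}e^{u_{ij}} .
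\]
In the inner integral write each exponential as $1+(e^u-1)$ and expand. A particle that does not occur in a term contributes exactly $\tilde\zeta_i$. For one that does occur we use $|\tilde\lambda_i|\le C|\tilde\zeta_i|\pi_i$. Each factor involves at most two particles, and $1+C(e^{|u|}-1)\le e^{C|u|}$ for $C\ge1$. The inner integral is therefore bounded by
\[
\prod_i|\tilde\zeta_i|\int\prod_id\pi_i\ \exp\Big\{C\sum_i|v_i|+C\sum_{i<j}|u_{ij}|\Big\}.
\]
We use (\ref{pair})--(\ref{stab}) together with $2m_im_y\le R_0^{-1/2}m_i^2/r_i^2+R_0^{1/2}r_i^2m_y^2$, and split $|\ell_i(A_\s)|$ in the same way. The last exponent is then at most
\[
\delta\sum_i\frac{m_i^2}{r_i^2}+\delta\sum_ym_y^2+q(A_\s),\qquad q(A)=R_0^{1/2}\sum_i\frac{r_i^2|\ell_i(A)|^2}{m_i^2},
\]
where terms with $m_i=0$ are omitted.

The modulus of the outer exponential is at most the average of $e^{{\rm Re}\,\ell_*(A_\h+A_\s)}$ over $A_\h$. By H\"older's inequality with three exponents equal to $3$, it remains to bound the three averages
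\[
\E\,e^{9\sum_yQ_y(A)},\qquad\E\,e^{3q(A_\s)},\qquad\int e^{3\delta\sum m_i^2/r_i^2+3\delta\sum m_y^2}\prod d\pi_i\prod d\pi_y .
\]
The third is at most $\exp\{C\sum r_i^{-2}+C\sum_y1\}$, by (\ref{mom}) and Lemma \ref{Lrep}(ii).

For the other two we use an elementary fact about Gaussian measures. If a quadratic form $q\ge0$ is at most $1/4$ of the squared Cameron--Martin norm, then $\E e^q\le e^{2\E q}$. For $u=\sum e^{i\nu t}u_\nu$ this squared norm is at least $c\sum_\nu(1+\nu^2)\|D_\nu u_\nu\|_2^2$, and it is finite only if $\hat u_\nu$ is supported in the support of the form factor.

In the first average the condition holds if $\varepsilon$ is small enough, because of the ultraviolet cutoff. This fixes $\varepsilon$. Moreover $\E Q_y\le C$.

In the second average $\hat u_\nu$ is supported in $|k|\le2\rho\le1/R$. For such fields, Sobolev's inequality in the disjoint balls gives
\[
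\sum_ir_i^2\|u\|_i^2\le CR_0^{-1}\sum_{j\le10}R^{2j}\|\nabla^ju\|_2^2\le CR_0^{-1}\|u\|_2^2 .
\]
By (\ref{size}), $q$ is then at most $CR_0^{-1/2}$ times the squared Cameron--Martin norm. By (\ref{pair}), $\E q(A_\s)\le CR_0^{1/2}\rho^3\sum r_i^2\le\sum r_i^{-2}$. Together with the prefactor $\prod_y(Cn_y^3)^{n_y}$, these bounds give (\ref{Kup}).
\end{proof}

\section{The Classical Gas}\label{classical}

It remains to prove Lemma \ref{Lcl}.

\begin{proof}[The upper bound]
Two differentiations show, as in \cite{HS}, that
\[
\varphi(r)=\frac83\int_0^\infty h(r/s)\,\tilde\varphi(s)\frac{ds}{s^2},\qquad\tilde\varphi(s)=-\frac{s^5}8\Big(\frac{\varphi''(s)}s\Big)'\in C_c^\infty(0,\infty).
\]
Thus $V(1,\infty)+tG_\varphi$ is obtained from $V(1,\infty)$ by inserting in (\ref{fdl}) the weight $1+t\tilde\varphi(\kappa s)$, which lies in $[0,2]$ for small $|t|$. Fix a small $\tau>0$. Split this energy into $V_1+V_2+V_3$, according as $\kappa s<\tau$, $\tau<\kappa s<1/\tau$ or $\kappa s>1/\tau$. As in (\ref{pos}), $V_3\ge-C\tau\kappa^3|\Omega|$.

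The pair potential of $V_2$ is $4\pi\kappa\,u(\kappa x)$, where $u$ does not depend on $\rho$, has finite range, and satisfies $0\le\hat u\le k^{-2}+t\hat\varphi/4\pi$. We have $u(x-y)=\int\one_\Ball(x)\one_\Ball(y)\,d\sigma(\Ball)$ with a positive measure $\sigma$ on balls. Hence
\[
\beta V_2=Q-\tfrac12\kappa^3|\Omega|\,u(0),\qquad Q=\frac12\int\xi_\Ball^2\,d\sigma,\qquad\xi_\Ball=\sqrt{4\pi\beta\kappa}\sum_{\kappa x_i\in\Ball}e_i .
\]
After removing the constants we replace $\langle\cdot\rangle_0$ by the expectation $\E$ for Poisson processes in $\Omega$ with intensities $\rho_a$. This costs $O(\ln|\Omega|)$ in the logarithm. We apply H\"older's inequality to $e^{-Q}$, $e^{-\beta V_1}$ and $e^{C\Psi}$, with exponents $p>1$, $p'$ and $p'$.

\emph{The factor with $Q$.} Pave $\kappa\Omega$ by cubes of side $l$, and keep only the balls contained in one cube. The cubes are then independent. By neutrality the $\xi_\Ball$ are centered, and their covariance is $|\Ball\cap\Ball'|$. By the central limit theorem in $L^2(d\sigma)$, the contribution of a cube to $\E e^{-pQ}$ tends to $\det(1+p\mathcal K)^{-1/2}$ as $\rho\to0$. Here $\mathcal K\ge0$ is the compression to the cube of the convolution with $u$, minus a positive operator of trace at most $C_\tau l^2$. Concavity of the logarithm gives
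\[
\ln\det(1+p\mathcal K)\ge l^3\int\ln(1+p\hat u)\frac{dk}{(2\pi)^3}-pC_\tau l^2 .
\]
Let $l\to\infty$. Together with the constant $\frac12u(0)$, this factor contributes at most $p^{-1}I(p\hat u)$ per unit of $\kappa^3|\Omega|$.

\emph{The factor with $V_1$.} For a ball with mean particle number $\bar n$ let $U_\Ball=\sum_{i<j,\ x_i,x_j\in\Ball}e_ie_j$. For $0\le\gamma\le\gamma_0$ we claim that
\begin{equation}\label{cell}
\ln\E e^{-\gamma U_\Ball}\le C(\gamma_0)(\gamma\bar n)^2 .
\end{equation}
Indeed, let $\phi$ be a standard Gaussian variable. The sine-Gordon transformation bounds the expectation by the average of $e^{F(\phi)}$, where $F=\sum_a\bar n_a(e^{\gamma e_a^2/2}\cos(\sqrt\gamma e_a\phi)-1)$. This $F$ has mean zero, and $F\le C\gamma\bar n$ and $|F|\le C\gamma\bar n(1+\phi^2)$. Treating $\gamma\bar n\le1$ and $\gamma\bar n>1$ separately gives (\ref{cell}).

Put $s_*=\tau/\kappa$, and choose a probability density $\varrho(s)\ge c(s^{-2}+(ss_*)^{-1/2})$ on $[1,s_*]$. Then $p'\beta V_1$ is an average, over $s$ with law $\varrho$ and over translations, of $\gamma(s)\sum_\Ball U_\Ball$. The sum is over the disjoint balls of diameter $s$ centered on a lattice $s\mathbb Z^3$, and $0\le\gamma(s)\le Cp's^{-2}/\varrho(s)\le Cp'$. Convexity of $\ln\E\exp$ and (\ref{cell}) give
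\[
\ln\E e^{-p'\beta V_1}\le C_p\,\rho^2|\Omega|\int_1^{s_*}\frac{ds}{s\varrho(s)}\le C_p\,\tau\kappa^3|\Omega| .
\]

\emph{The factor with $\Psi$.} We have $\psi(d)\le R^{-2}+\one(d\le200R_0)+\sum_s4s^{-2}\one(d\le s)$, where $s$ runs over the numbers $2^j200R_0\le2R$. The number of particles with $d_i\le s$ is at most $8$ times the translation average of $\sum n\one(n\ge2)$, summed over the occupation numbers $n$ of a grid of cubes of side $2s$. For a Poisson variable with bounded mean $\bar n$, and bounded $\gamma\ge0$, we have $\ln\E e^{\gamma n\one(n\ge2)}\le C\gamma\bar n^2$. Use convexity again, with weight $1/3$ for each of the first two terms and equal weights for the $O(\ln(1/\rho))$ others. All the resulting $\gamma$ are bounded, and so
\[
\ln\E e^{p'C\Psi}\le C_p|\Omega|\,(\rho R^{-2}+\rho^2R_0^3+\rho^2R)\le C_p\,\rho^{5/3}|\Omega| .
\]

Since $I$ is monotone, the upper bound follows on letting $\rho\to0$, $l\to\infty$, $\tau\to0$ and $p\to1$, in this order.
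\end{proof}

\begin{proof}[The lower bound]
We use the Gibbs variational principle, with a trial measure supported in $\mathcal A$. Fix $l$ and $\tau$; constants may now depend on them.

A \emph{cell} is a cube of side $l/\kappa$. A \emph{block} is a cube of side $S\sim\rho^{-4/7}$ made of $n_*$ cells. Fill $\Omega$ with blocks separated by gaps $201R_0$, staying more than $5R$ away from $\partial\Omega$. Distribute each nuclear species as evenly as possible among the blocks, and add electrons so that each block is neutral. By Stirling's formula the cost in relative entropy is at most
\[
C|\Omega|\big(\rho R_0/S+S^{-3}\ln(1/\rho)\big)=o(\kappa^3)|\Omega| .
\]
The blocks will be independent. We describe the measure in one block, starting from the uniform measure $P_0$.

For a cell $c$ and $k\in(2\pi/l)\mathbb Z^3$ put
\[
\xi_c(k)=\Big(\sum_{x_i\in c}e_i^2\Big)^{-1/2}\sum_{x_i\in c}e_ie^{i\kappa k\cdot x_i},
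\]
with $\xi_c=0$ for an empty cell. Let $\mathcal M$ be the set of such $k$ with $\tau\le|k|\le1/\tau$. Let $\mathbf n$ record which particle lies in which cell. Let $\Gamma_c$ be $\exp\{-\frac12\sum_{\mathcal M}k^{-2}|\xi_c(k)|^2\}$ divided by its $P_0$-expectation given $\mathbf n$, and put $P=P_0\prod_c\Gamma_c$. By Jensen's inequality $\Gamma_c\le C$.

The variable $\mathbf n$ has the same law under $P$ and $P_0$, and given $\mathbf n$ the cells are independent. Since $\Gamma_c$ is invariant under translations of the cell regarded as a torus, each particle is still uniform in its cell. As $\rho\to0$, under $P_0$ and given $\mathbf n$, the $\xi_c(k)$ with $k\ne0$ become standard complex Gaussians, independent except for $\xi_c(-k)=\overline{\xi_c(k)}$. Therefore
\begin{equation}\label{ent}
\E_P\ln\Gamma_c\to\frac12\sum_{k\in\mathcal M}\Big[\ln(1+k^{-2})-\frac1{1+k^2}\Big].
\end{equation}

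Next consider the Coulomb energy $V$ of the block. Neutrality gives $\E_{P_0}V\le0$. The mean interaction between different cells is the same under $P$ and $P_0$. For the energy $V_c$ inside a cell we may average the Coulomb kernel over the torus translations. This gives
\[
\beta(\E_P-\E_{P_0})V_c=\frac12\sum_{k\ne0}w_l(k)\,\E_{P_0}\big[\gamma_c(\Gamma_c-1)(|\xi_c(k)|^2-1)\big].
\]
Here $\gamma_c=4\pi\beta\kappa l^{-3}\sum_{x_i\in c}e_i^2$ tends to $1$ in $L^2$, and $w_l$ is the Fourier transform of $(4\pi|x|)^{-1}\prod_{j=1}^3(1-|x^j|/l)_+$. Given $\mathbf n$, the variables $|\xi_c(k)|^2-1$ have bounded variance and are orthogonal for $k\ne\pm k'$. Also $\sum w_l(k)^2<\infty$. We may thus pass to the limit term by term:
\begin{equation}\label{en}
\beta(\E_P-\E_{P_0})V_c\to-\frac12\sum_{k\in\mathcal M}\frac{w_l(k)}{1+k^2}.
\end{equation}
The function $w_l$ is the convolution of $k^{-2}$ with a Fej\'er kernel. Hence $w_l\ge k^{-2}-o(1)$ uniformly on $\mathcal M$ as $l\to\infty$. The sum of the right sides of (\ref{ent}) and (\ref{en}) is then at most $-l^3/12\pi$, up to a relative error that vanishes as $l\to\infty$ and then $\tau\to0$.

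Our trial measure $P'$ is $P$ conditioned on the event $\mathcal G$ that all distances in the block exceed $200R_0$. The pair density of $P$ is at most $C\rho^2$, so
\[
P(\mathcal G^c)\le C\rho^2S^3R_0^3\le C\rho^{3/35}.
\]
We check that the conditioning is harmless. Since $\|\ln\Gamma_c\|_{L^2(P)}\le C$, the entropy changes by $o(n_*)$. For the energy it suffices to show $\E_P[V\one_{\mathcal G^c}]\ge-o(n_*)$. By (\ref{pos}), $V(l/\kappa,\infty)\ge-Cn_*$. The rest of $V$ is a sum of $O(n_*)$ terms, each involving two equal or adjacent cells. For a symmetric kernel $w$, neutrality and the orthogonal decomposition of $w$ into constant, one-body and two-body parts give
\[
\E_{P_0}\Big(\sum_{i<j}e_ie_jw(x_i,x_j)\Big)^2\le C\rho^2\iint w^2 .
\]
For each of our terms the right side is at most $C\rho^2\kappa^{-4}\le C$. The same bound holds under $P$, since $\Gamma_c\le C$. Schwarz's inequality now gives the claim.

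The blocks interact through their mean charge densities $\bar q$. Conditioning on $\mathbf n$ shows that, for a function $u$ on a block,
\[
\E_P\Big(\sum_i e_iu(x_i)\Big)^2\le C\,\E_{P_0}\Big(\sum_i e_iu(x_i)\Big)^2\le C\rho\|u\|_2^2 .
\]
Hence $\|\bar q\|_2^2\le C\rho$ in each block under $P'$. The interaction between blocks is at most the Coulomb energy of the total mean density. Since $\bar q$ has integral zero in each block, Poincar\'e's inequality bounds this energy by $CS^2\rho=o(n_*)$ per block.

Finally, the pair density of the whole trial measure is at most $C\rho^2$. The mean of $\rho^{-2/15}\Psi$ is therefore at most $C\rho^{5/3-2/15}|\Omega|=o(\kappa^3)|\Omega|$. The factor $1+CR_0^{-3}$ tends to $1$. This completes the proof.
\end{proof}

\appendix

\section{The loop representation}\label{loops}

We prove Lemma \ref{Lrep} and the statements about (\ref{zeta}). Fix a particle, with data $x,y,r$. On $\Ball(y,6r)$ a smooth field has an expansion $u=\sum_{n\in\mathbb Z^3}u_n\phi_n$, with $\phi_n(z)=e^{in\cdot z/4r}$ and $|u_n|\le C(1+|n|)^{-8}\|u\|_i$. To get it, multiply by a cutoff function and extend periodically.

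\emph{The orbital part.} For a loop that stays in $\Ball(y,3r)$ let $\ell_\omega(A)=ie\int A(t,\omega_t)\cdot d\omega_t$. For a loop that leaves the ball put $\ell_\omega=0$. For $\nu\ne0$ we may take
\[
m_\nu=C\sum_n(1+|n|)^{-8}\Big|\int e^{i\nu t}\phi_n(\omega_t)\,d\omega_t\Big|
\]
on the loops that stay. For $\nu=0$ we subtract $u(x)$ from $u$, which is allowed because the loop is closed. We write $u(z)-u(x)=\tilde u(z)(z-x)$ with $\|\tilde u\|_i\le C\|\nabla u\|_i$ and expand $\tilde u$. This gives the same formula for $m_0$, with $(\omega_t-x)\otimes d\omega_t$ in place of $d\omega_t$.

The bridge satisfies $d\omega=d\mathcal W-(\omega-x)(\beta-t)^{-1}dt$, where $\mathcal W$ is a Brownian motion. The Burkholder--Davis--Gundy inequality holds with a constant $C\sqrt p$. It follows that $\|\int F\,d\omega\|_p\le C\sqrt{p/M}$ for adapted $|F|\le1$, and $\|\int F\,d\omega\|_p\le Cp/M$ for adapted $|F|\le|\omega-x|$. On loops that stay in the ball the integrand may be stopped at the exit time, so that $|\omega-x|\le5r$. Minkowski's inequality gives $\|m\|_p\le C\min(p,r\sqrt p)$ for an isolated particle. For a crowded particle it gives $\|m\|_p\le C\sqrt p/n_y$.

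\emph{The spin part.} Expand the time-ordered exponential. The term of order $n$ contains $n$ components of $B+B_0$. For each of them use
\[
b=\frac1{2\pi}\int_0^{2\pi}z^{-1}e^{zb}\,d\theta,\qquad z=n^{-1/2}e^{i\theta}.
\]
This term becomes an integral of $e^{\ell_\sigma(A+A_0)}$ against a complex measure of total variation at most $C^{n+1}n^{n/2}/n!$. Here $\ell_\sigma(A)=\sum_{k\le n}z_kB^{j_k}(t_k,\omega_{t_k})$ has size at most $C\sqrt n$.

We set $\ell=\ell_\omega+\ell_\sigma$ and absorb $e^{\ell(A_0)}$ into $\lambda_i$. Since $\ell_\omega$ is imaginary, $|e^{\ell(A_0)}|\le e^{Cn}$ and ${\rm Re}\,\Cv(\ell,\ell)\le Cn$, and likewise for $\Cv_\h$. The weights $C^nn^{n/2}/n!$ are summable for every $C$. For $\pi_i$ we take the product of the bridge measure and these normalized weights, with $C$ large and with uniform times, components and phases. We put $\ell=0$ on the loops that leave the ball. This proves the bounds on $|\tilde\lambda_i|$ and $m$ in (i).

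\emph{The constant $\zeta_a$.} The same representation applies to one particle in $\Omega$. By dominated convergence the limits in (\ref{zeta}) exist, and $\zeta_a=\int e^{\Cv(\ell,\ell)/2}d\lambda$, taken with $L=\infty$ and with no restriction on the loop. The trial state in which the field is in its Planck state shows that $\zeta_a$ is at least a positive multiple of its value for $\chi=0$. Hence $\zeta_a>0$.

The number $\tilde\zeta_i$ differs from $\zeta_i$ in three respects. Loops that leave the ball have weight at most $Ce^{-cr^2}$. The soft modes change $\Cv(\ell,\ell)$ by at most $C\rho^3m^2$. The finite size of $\mathcal U$ changes it by $o(1)m^2$ as $L\to\infty$. Thus $\tilde\zeta_i=\zeta_i+O(r^{-2})$.

\emph{A crowded site.} Let $\Upsilon$ be the standard Gaussian process indexed by the real Hilbert space $L^2([0,\beta];H^3(\Ball(y,5)))$, and put $\ell_\Upsilon(A)=\sqrt{2\varepsilon}\,\Upsilon(B)$. The average of $e^{t\ell_\Upsilon(A)}$ is $e^{t^2Q_y(A)}$. The Fourier coefficients of ${\rm curl}\,u$ are at most $C(1+|n|)^{-7}\|D_\nu u\|_y$, and $\|\phi_n\|_{H^3}\le C(1+|n|)^3$. Hence the size of $\ell_\Upsilon$ has $L^p$ norm at most $C\sqrt p$. We take $\ell_y$ to be $\ell_\Upsilon$ plus the $n_y$ orbital functionals, which are imaginary, and $\pi_y$ to be the joint law of $\Upsilon$ and the loops. The prefactors $q_i(3M_in_y^2/4\pi\beta)^{3/2}$ account for $(Cn_y^3)^{n_y}$. This proves (ii). \qed

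\section{Two lemmas about traces}

The first lemma refines the localization lemma of \cite[Appendix B]{LLo} by keeping the localizing functions inside the trace.

\begin{lm}\label{B1}
Let $J$ be an isometry, $U$ a bounded self-adjoint operator, and $\widetilde H$ a self-adjoint operator with $\tr e^{-\widetilde H}<\infty$. If $H\ge J^*\widetilde HJ+U$ as quadratic forms, then $\tr e^{-H}\le\tr\big(e^{-\widetilde H}Je^{-U}J^*\big)$.
\end{lm}

\begin{proof}
We may assume $\widetilde H\ge0$. Put $G=J^*e^{-\widetilde H}J$. Operator convexity of the inverse gives $(G+t)^{-1}\le J^*(e^{-\widetilde H}+t)^{-1}J$ for $t>0$. Subtract $(1+t)^{-1}$ and integrate over $t$ to get $-\ln G\le J^*\widetilde HJ$. By the min-max principle and the Golden--Thompson inequality, $\tr e^{-H}\le\tr e^{\ln G-U}\le\tr Ge^{-U}$.
\end{proof}

The second lemma reverses the Golden--Thompson inequality, at the price of a gradient term.

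\begin{lm}\label{B2}
Let all particles of $Y$ be isolated, and let $U(X)$ be a bounded Lipschitz function. Then
\[
\tr e^{-U}e^{-\beta H_Y}\le\tr e^{-H'},\qquad H'=\beta H_Y+U-\beta\sum_iM_i^{-1}|\nabla_iU|^2 .
\]
\end{lm}

\begin{proof}
Let $S_t=e^{-tU}e^{-t\beta H_Y}$ and $u=S_tu_0$ for $0<t\le1$. Since
\[
{\rm Re}\,(e^{-tU}u,H_Ye^{tU}u)=(u,H_Yu)-t^2\sum_iM_i^{-1}\big\|\,|\nabla_iU|\,u\big\|^2,
\]
we have $\frac d{dt}\|u\|^2\le-2(u,H'u)$. Let $E_1\le E_2\le\cdots$ be the eigenvalues of $H'$. The same computation on the $n$-fold antisymmetric tensor power of the Hilbert space gives $\|\wedge^nS_1\|\le e^{-(E_1+\dots+E_n)}$. The left side is the product of the $n$ largest singular values of $S_1$. Since this holds for all $n$, the sum of the singular values is at most $\sum_je^{-E_j}$, by Weyl's majorization lemma.
\end{proof}

\end{document}
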